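\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,esint}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\numberwithin{equation}{section}

\def\div{{\rm div}_m}
\def\R{\mathbb{R}}
\def\eps{\varepsilon}

\begin{document}

\title[The critical $p$-Laplace equation]{Local gradient estimate for the critical $p$-Laplace equation on manifolds with nonnegative Ricci curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a local gradient estimate of Cheng-Yau type for positive solutions of the critical $p$-Laplace equation on reversible Finsler measure spaces with nonnegative weighted Ricci curvature. It yields a Harnack inequality of Schoen type and the classification of all entire solutions, with no assumption on their energy or growth. In particular, for all $1<p<n$, Euclidean space is the only complete Riemannian $n$-manifold with nonnegative Ricci curvature that carries a positive solution.
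\end{abstract}

\maketitle

\section{Introduction}

The Euler-Lagrange equation of the Sobolev inequality governs concentration in many geometric variational problems. In the semilinear case its entire solutions on $\R^n$ were found by Caffarelli-Gidas-Spruck \cite{CGS}. Schoen then obtained a local form of their theorem, see \cite{LZ}.

\

\noindent{\bf Theorem A} (\cite{CGS, LZ}). {\it Let $n\geq 3$ and let $u>0$ solve $-\Delta u=u^{\frac{n+2}{n-2}}$. If $u$ is defined on $B_{3R}\subset\R^n$, then
$$\sup_{B_R}u\cdot\inf_{B_{2R}}u\leq C_nR^{2-n}.$$
If $u$ is defined on $\R^n$, then $u=(\mu_1+\mu_2|x-x_0|^2)^{-\frac{n-2}{2}}$ for some $x_0\in\R^n$ and $\mu_1,\mu_2>0$.}

\

The classical proofs rest on reflections and the Kelvin transform, which are not available on a manifold or for the $p$-Laplacian. This has led to the following problem, studied in \cite{CM, FMM, CFP, SW}. Suppose that a complete Riemannian manifold with $Ric\geq0$ carries a positive solution of the critical equation. Must it be Euclidean, even if nothing is assumed about the solution at infinity? The purpose of this paper is to give an affirmative answer in every dimension and for every $p$.

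The argument needs little of the Riemannian structure, so we work on a Finsler measure space $(M^n,F,m)$, $n\geq2$, whose weighted Ricci curvature $Ric_N$ is nonnegative. We assume that $F$ is reversible, and that it is uniformly convex and uniformly smooth: for some constants $0<\lambda\leq\Lambda$ and all $V\neq0$ and $W$ in the same tangent space,
\begin{equation}\label{unif}
\lambda F^2(W)\leq g_V(W,W)\leq\Lambda F^2(W).
\end{equation}
A Riemannian manifold with $Ric\geq 0$ and its volume measure is the case $\lambda=\Lambda=1$, $N=n$. For $1<p<N$ we consider
\begin{equation}\label{eq}
-\Delta_pu=u^{p^*-1},\qquad p^*=\frac{Np}{N-p}.
\end{equation}
A solution always means a weak solution in $W^{1,p}_{\rm loc}\cap L^\infty_{\rm loc}$. The definitions are recalled in Section 2.

Our main results are the following two theorems.

\begin{theorem}\label{main}
Let $(M^n,F,m)$ be a complete, noncompact, reversible Finsler measure space satisfying \eqref{unif} and $Ric_N\geq0$ for some $N\in[n,\infty)$. Let $1<p<N$, and let $u$ be a positive solution of \eqref{eq} in $B_{2R}(o)$. Then there is a constant $C=C(N,p,\lambda,\Lambda)$ such that
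$$F(\nabla\log u)^p+u^{p^*-p}\leq\frac{C}{R^p}\left(\frac{u}{\inf_{B_R(o)}u}\right)^{\frac{p(p-1)}{N-p}}\quad\hbox{ in }B_R(o).$$
\end{theorem}

\begin{theorem}\label{class}
Let $(M^n,F,m)$, $N$ and $p$ be as in Theorem \ref{main}. Equation \eqref{eq} has a positive solution on $M$ if and only if $N=n$ and there is a point $x_0$ for which $r^{-n}m(B_r(x_0))$ is independent of $r$. The positive solutions are exactly the functions
\begin{equation}\label{bubble}
u=\left(\mu_1+\mu_2\,d(x_0,\cdot)^{\frac{p}{p-1}}\right)^{-\frac{n-p}{p}},\qquad \mu_1\mu_2^{p-1}=\frac1n\left(\frac{p-1}{n-p}\right)^{p-1},
\end{equation}
where $x_0$ is such a point and $\mu_1,\mu_2>0$.
\end{theorem}

\noindent\textbf{Remarks.}
\begin{itemize}
\item[(i)] Theorem \ref{main} is a counterpart of the Cheng-Yau estimate \cite{CY} at the critical exponent, and it is sharp. For a function \eqref{bubble}, $o=x_0$ and large $R$, the two sides are comparable at every point of $B_R(o)$. The Riemannian constant depends only on $n$ and $p$.
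\item[(ii)] On Riemannian manifolds with $p=2$, Catino-Monticelli \cite{CM} proved the conclusion of Theorem \ref{class} for $n=3$, and in higher dimensions for solutions with finite energy or suitable decay. See also Fogagnolo-Malchiodi-Mazzieri \cite{FMM}. Ciraolo-Farina-Polvara \cite{CFP} removed the extra assumptions for $n\leq5$. Sun-Wang \cite{SW} treated the $p$-Laplacian for $p$ above a threshold of order $n/3$, and for smaller $p$ under additional hypotheses on $u$. These are the closest results known to us.
\item[(iii)] On $\R^n$, solutions of finite energy were classified in \cite{DMMS, V1, Sc}, and for general norms by Ciraolo-Figalli-Roncoroni \cite{CFR}. The energy condition was removed for restricted ranges of $p$ by Catino-Monticelli-Roncoroni \cite{CMR}, Ou \cite{Ou} and V\'etois \cite{V2}. Theorem \ref{class} removes it for all $p$ and all smooth, strongly convex, even norms. The Euclidean equation is under very active study, and we claim no priority for that special case.
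\end{itemize}

\

The proof starts from a known consequence of the Bochner formula. With $v=u^{-p/(N-p)}$, the function $P=\Delta_pv$ is a subsolution of a linearized equation. This identity goes back to Obata \cite{Ob}, Gidas-Spruck \cite{GS} and Serrin-Zou \cite{SZ}; for its formulation through $P$ see \cite{W, Ou, CFP}. The works \cite{CM, CFP, SW, CMR, Ou, V2} integrate such identities against cut-off functions on large balls, and their restrictions on $n$ and $p$ come from the resulting error terms. A pointwise cut-off argument meets another obstacle: the Ricci curvature does not control the linearized operator applied to the distance function.

For $p$-harmonic functions and for Finsler harmonic functions, Wang-Zhang \cite{WZ} and Xia \cite{X} overcame the latter obstacle by feeding the Bochner inequality into Moser's iteration, which needs only volume doubling and a Poincar\'e inequality. We adopt this idea. Here it cannot be applied on one large ball, because the coefficients degenerate wherever $u$ concentrates. We therefore run the iteration on balls whose radius is set by the value of $v$. If $P$ is nearly maximal at the center of such a ball, we find a nearby point where $v$ is larger by a definite factor and $P$ is still nearly maximal. Each step loses a constant factor in the error. The main new point is that these losses do not accumulate. Once $v$ has grown at the rate of the model solution, the weak Harnack inequality with an almost optimal exponent shows that a connected component of a low sublevel set of $v$ cannot be long. The maximum principle on that component restores the error to its initial size, and the process can be repeated.

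\

We record two applications. The first answers the problem stated above.

\begin{corollary}\label{riem}
Let $(M^n,g)$ be a complete Riemannian manifold with $Ric\geq0$, and let $1<p<n$. If $-\Delta_pu=u^{\frac{np}{n-p}-1}$ has a positive solution on $M$, then $M$ is isometric to $\R^n$ and $u$ is given by \eqref{bubble}.
\end{corollary}

\begin{corollary}\label{harn}
In the setting of Theorem \ref{main}, there is $C=C(N,p,\lambda,\Lambda)$ such that
$$\sup_{B_R(o)}u\cdot\Big(\inf_{B_R(o)}u\Big)^{p-1}\leq CR^{p-N},\qquad
\int_{B_{R/4}(o)}\big(F(\nabla u)^p+u^{p^*}\big)dm\leq C\,\frac{m(B_R(o))}{R^N}.$$
\end{corollary}

Section 2 collects the facts we need from Finsler geometry. Section 3 contains the weak Harnack inequality and a maximum principle for $P$. Theorem \ref{main} is proved in Section 4, and Theorem \ref{class} and the corollaries in Section 5.

\section{Preliminaries on Finsler geometry}

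We follow \cite{Oh, OS1, OS2}. A reader interested only in Corollary \ref{riem} may read $F$ and $F^*$ as the Riemannian norm, $g_V$ as $g$, and $S$ as $0$. From now on $(M,F,m)$, $N$ and $p$ are as in Theorem \ref{main}. Unless stated otherwise, positive constants $c,C,c_0,C_0,\dots$ depend only on $N,p,\lambda,\Lambda$.

\subsection{Finsler measure spaces}

Let $M^n$ be a connected manifold without boundary. A \emph{reversible Finsler structure} is a function $F:TM\to[0,\infty)$, smooth off the zero section, such that $F(tV)=|t|F(V)$ for $t\in\R$ and the fiberwise Hessian $g_V$ of $F^2/2$ at each $V\neq0$ is positive definite. The measure $m$ has a smooth positive density. Lengths of curves define a distance $d$, whose open balls are denoted by $B_r(x)$. By completeness, closed balls are compact and any two points are joined by a minimal geodesic.

Let $F^*$ be the dual norm and $g^{ij}(V)$ the inverse matrix of $g_V$. By \eqref{unif},
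\begin{equation}\label{dual}
\Lambda^{-1}F^*(\xi)^2\leq g^{ij}(V)\xi_i\xi_j\leq\lambda^{-1}F^*(\xi)^2.
\end{equation}

\subsection{Gradient, Hessian and $p$-Laplacian}

The \emph{gradient} $\nabla f$ is determined by $g_{\nabla f}(\nabla f,\cdot)=Df$ where $Df\neq0$, and is zero elsewhere. One has $F(\nabla f)=F^*(Df)$. The map $Df\mapsto\nabla f$ has differential $g^{ij}$. Integrating along a segment of covectors, we get
\begin{equation}\label{mono}
\begin{split}
(Df_1-Df_2)(\nabla f_1-\nabla f_2)&\geq\Lambda^{-1}F^*(Df_1-Df_2)^2,\\
F(\nabla f_1-\nabla f_2)&\leq\lambda^{-1}F^*(Df_1-Df_2).
\end{split}
\end{equation}

The divergence is defined by $\int\phi\,\div Y\,dm=-\int D\phi(Y)\,dm$ for test functions $\phi$. We put
$$\Delta f=\div(\nabla f),\qquad \Delta_pf=\div\big(F(\nabla f)^{p-2}\nabla f\big).$$
Strict convexity of $(F^*)^p$ gives the usual \emph{comparison principle}. If $f_1,f_2$ are Lipschitz on the closure of a bounded open set $\Omega$ and $\Delta_pf_1\geq\Delta_pf_2$ weakly in $\Omega$, then $f_1-f_2$ attains its maximum on $\partial\Omega$.

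Positive solutions of \eqref{eq} are of class $C^1$ with locally H\"older continuous gradient \cite{D, To}. By Schauder theory they are smooth where $Du\neq0$.

Let $f$ be smooth with $Df\neq0$. Then $g_{\nabla f}$ is a Riemannian metric, and we write $\nabla^{\nabla f}$ for its gradient. The \emph{Hessian} $\nabla^2f$ is the covariant derivative of $\nabla f$ for the Chern connection with reference vector $\nabla f$. It is a $g_{\nabla f}$-symmetric endomorphism, and
\begin{equation}\label{hess}
\nabla^{\nabla f}f=\nabla f,\qquad \nabla^{\nabla f}\big(F(\nabla f)^2/2\big)=\nabla^2f(\nabla f).
\end{equation}

\subsection{Weighted Ricci curvature and Bochner formula}

Along the geodesic $\gamma$ with $\dot\gamma(0)=V$, write $m=e^{-\Psi}{\rm vol}_{g_{\dot\gamma}}$. Following Ohta \cite{Oh}, set
$$S(V)=(\Psi\circ\gamma)'(0),\quad Ric_\infty(V)=Ric(V)+(\Psi\circ\gamma)''(0),\quad Ric_N=Ric_\infty-\frac{S^2}{N-n}.$$
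For $N=n$, the condition $Ric_n\geq0$ means that $S=0$ and $Ric_\infty\geq0$.

\begin{theorem}[\cite{OS2}, Section 3]\label{boch}
If $f$ is smooth and $Df\neq0$, then $\Delta f={\rm tr}\,\nabla^2f-S(\nabla f)$ and
$$\div\Big(\nabla^{\nabla f}\frac{F(\nabla f)^2}{2}\Big)=D(\Delta f)(\nabla f)+Ric_\infty(\nabla f)+|\nabla^2f|^2_{g_{\nabla f}}.$$
\end{theorem}

\begin{theorem}\label{comp}
The condition $Ric_N\geq0$ has the following consequences for every $x\in M$.
\begin{itemize}
\item[(i)] The function $r^{-N}m(B_r(x))$ is nonincreasing.
\item[(ii)] The function $d=d(x,\cdot)$ satisfies $\Delta d\leq(N-1)/d$ weakly in $M\setminus\{x\}$.
\item[(iii)] Let $s>1$. Put $\kappa=N/(N-s)$ if $s<N$, and let $\kappa>1$ be arbitrary if $s\geq N$. For Lipschitz $f$ with mean $\bar f$ on $B=B_r(x)$,
$$\Big(\fint_B|f-\bar f|^{\kappa s}dm\Big)^{1/\kappa}\leq C(N,s,\kappa)\,r^s\fint_BF^*(Df)^sdm.$$
\end{itemize}
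\end{theorem}

Part (i) is in \cite{Oh} and part (ii) in \cite{OS1}. The space satisfies $CD(0,N)$ by \cite{Oh}, hence a $(1,1)$-Poincar\'e inequality by \cite{R}. Part (iii) follows from this and (i) by \cite[Sections 5 and 9]{HK}.

By (ii), for every nonnegative $\chi\in C^1(0,\infty)$,
\begin{equation}\label{radial}
\div\big(\chi(d)\nabla d\big)\leq\chi'(d)+(N-1)\frac{\chi(d)}{d}
\end{equation}
weakly in $M\setminus\{x\}$. If $\chi\in C^1[0,\infty)$ and $\chi(0)=0$, this holds in all of $M$.

\section{Weak Harnack inequality and maximum principle}

We use the notation
$$p'=\frac p{p-1},\quad a=\frac{N-p}{p},\quad k=\frac{N-p}{p-1}=ap',\quad \alpha=\frac N{p'},\quad \beta=a^{1-p}.$$

\subsection{Moser's iteration}

\begin{lemma}\label{WH}
Let $s\in\{2,p\}$, $K\geq1$ and $0<q<\kappa(s-1)$, with $\kappa$ as in Theorem \ref{comp}. Let $\varphi\geq0$ be locally Lipschitz in $B_{2r}=B_{2r}(x)$. Suppose that a measurable vector field $Y$ satisfies, in $B_{2r}$,
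\begin{equation}\label{struct}
D\varphi(Y)\geq K^{-1}F^*(D\varphi)^s,\qquad F(Y)\leq KF^*(D\varphi)^{s-1},\qquad \div Y\leq0.
\end{equation}
Then
$$\Big(\fint_{B_r}\varphi^qdm\Big)^{1/q}\leq C(N,s,K,q)\inf_{B_r}\varphi.$$
\end{lemma}

This is the standard weak Harnack inequality; see \cite{Tr}, \cite[Chapter 3]{HKM} and \cite[Chapter 2]{SC}. It depends on the space only through Theorem \ref{comp}(i) and (iii). We recall the steps, since the first one is needed again.

Adding a constant that is later sent to zero, assume that $\inf\varphi>0$. Testing with $\zeta^s\varphi^{-\sigma}$, where $\sigma>0$ and $\zeta$ is a cut-off function, gives
\begin{equation}\label{cacc}
\int\zeta^s\varphi^{-\sigma-1}F^*(D\varphi)^sdm\leq C\sigma^{-s}\int\varphi^{s-1-\sigma}F^*(D\zeta)^sdm.
\end{equation}
If $t=s-1-\sigma\neq0$ and $r\leq r'<r''\leq3r/2$, Theorem \ref{comp}(iii) turns this into
$$\Big(\fint_{B_{r'}}\varphi^{\kappa t}dm\Big)^{1/\kappa}\leq C\Big(1+\frac{|t|}{\sigma}\Big)^s\Big(\frac r{r''-r'}\Big)^s\fint_{B_{r''}}\varphi^tdm.$$
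One iterates this for $t<0$ and for $0<t\leq q/\kappa$. The choice $\sigma=s-1$ in \eqref{cacc} bounds the mean oscillation of $\log\varphi$ on $B_{3r/2}$. The lemma of Bombieri and Giusti \cite[Lemma 2.2.6]{SC} joins the two iterations.

In particular, Lemma \ref{WH} applies to any nonnegative $\varphi$ with $\Delta_p\varphi\leq0$, for all $q<N/k$.

\begin{lemma}\label{mass}
Let $\varphi\in C^1(B_{2r})$ be nonnegative, and let $-\Delta_p\varphi=f\geq0$ with $f$ continuous. Then
$$\int_{B_{r/2}}f\,dm\leq Cr^{-p}m(B_r)\Big(\inf_{B_r}\varphi\Big)^{p-1}.$$
\end{lemma}

\begin{proof}
We may again assume that $\inf\varphi>0$. Fix $0<\sigma<\min\{p-1,p/(N-p)\}$, so that $p-1-\sigma$ and $(\sigma+1)(p-1)$ lie in $(0,N/k)$. Let $\zeta$ be a cut-off function in $B_r$ with $\zeta=1$ on $B_{r/2}$ and $F^*(D\zeta)\leq C/r$. Testing with $\zeta^p$ and using H\"older's inequality, we have
$$\int f\zeta^pdm\leq\frac Cr\Big(\int\zeta^p\varphi^{-\sigma-1}F(\nabla\varphi)^pdm\Big)^{1/p'}\Big(\int_{B_r}\varphi^{(\sigma+1)(p-1)}dm\Big)^{1/p}.$$
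Apply \eqref{cacc} to the first factor, and then Lemma \ref{WH} to both factors.
\end{proof}

\subsection{The function $P$}

Let $u$ be a positive solution of \eqref{eq} on an open set. Put
$$v=u^{-1/a},\qquad h=F(\nabla v).$$
Since $(a+1)(p-1)=\alpha$ and $a(p^*-1)=\alpha+1$, equation \eqref{eq} is equivalent to
\begin{equation}\label{P}
\Delta_pv=P,\qquad P:=\frac{\alpha h^p+\beta}{v}.
\end{equation}
The function $P$ is positive and continuous. For $T>0$, the substitution
\begin{equation}\label{scal}
(F,v,P)\longmapsto(TF,\,Tv,\,P/T)
\end{equation}
preserves \eqref{P} and all hypotheses on the space.

The model solution is described by
$$\omega(t)=\frac1{p'}N^{-\frac1{p-1}}t^{p'},\qquad U(t)=(\beta+\omega(t))^{-a}.$$
We have
\begin{equation}\label{om}
\omega'(t)^{p-1}=\frac tN,\qquad \alpha\,\omega'(t)^p=\omega(t).
\end{equation}
Thus $\beta+\omega$ solves the radial form of \eqref{P} in dimension $N$, with $P=1$. For $d=d(x,\cdot)$, inequality \eqref{radial} gives
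\begin{equation}\label{barrier}
\Delta_p\,\omega(d)\leq1,\qquad -\Delta_pU(d)\leq U(d)^{p^*-1}\quad\hbox{ weakly in }M.
\end{equation}
We also note that, for $f\in C^1$,
\begin{equation}\label{lip}
f\geq0,\quad \alpha F(\nabla f)^p\leq f\quad\Longrightarrow\quad\omega^{-1}(f)\hbox{ is $1$-Lipschitz along curves}.
\end{equation}
Indeed, \eqref{om} gives $F(\nabla\omega^{-1}(f+\eps))\leq1$ for every $\eps>0$.

On the set $\{h>0\}$, let $g=g_{\nabla v}$ and let $\hat\nabla$ be its gradient. Put $e=\nabla v/h$ and $\mathcal A={\rm Id}+(p-2)\,g(e,\cdot)\,e$. The eigenvalues of $\mathcal A$ are $1$ and $p-1$, so
$$L\phi=\div\big(v^{2-N}h^{p-2}\mathcal A\hat\nabla\phi\big)$$
is an elliptic operator with smooth coefficients on this set. The next lemma is the Finsler form of the identity mentioned in the introduction.

\begin{lemma}\label{sub}
On $\{h>0\}$ we have $LP\geq0$. Moreover, for $\gamma>0$,
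\begin{equation}\label{Lv}
L(v^\gamma)=(p-1)\gamma\,v^{\gamma-N}\big(\beta-(a-\gamma)h^p\big).
\end{equation}
\end{lemma}

\begin{proof}
Write $H=\nabla^2v$, $b=g(He,e)$ and $W=h^{p-2}\nabla v$. By \eqref{hess}, $\hat\nabla h=He$, and therefore
$$P=\div W=h^{p-2}\big(\Delta v+(p-2)b\big).$$
Consider the vector field
$$Z=h^{p-2}\mathcal A\hat\nabla(h^p/p)=h^{2p-4}\big(\hat\nabla(h^2/2)+(p-2)b\nabla v\big).$$
Using Theorem \ref{boch} for the first line, we compute
\begin{align*}
h^{4-2p}\div Z&=D(\Delta v)(\nabla v)+Ric_\infty(\nabla v)+|H|^2+(p-2)\big(Db(\nabla v)+b\Delta v\big)\\
&\quad+2(p-2)|He|^2+2(p-2)^2b^2,\\
h^{4-2p}DP(W)&=D(\Delta v)(\nabla v)+(p-2)\big(Db(\nabla v)+b\Delta v\big)+(p-2)^2b^2.
\end{align*}
The difference of the right-hand sides is
$$Ric_\infty(\nabla v)+|H|^2+2(p-2)|He|^2+(p-2)^2b^2=Ric_\infty(\nabla v)+|\mathcal A^{1/2}H\mathcal A^{1/2}|^2.$$
Since $Ric_N\geq0$, this is at least
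$$\frac{S(\nabla v)^2}{N-n}+\frac{({\rm tr}\,H+(p-2)b)^2}{n}\geq\frac{({\rm tr}\,H+(p-2)b-S(\nabla v))^2}{N}=\frac{h^{4-2p}P^2}{N},$$
where the terms containing $S$ are absent if $N=n$. Hence
\begin{equation}\label{pb}
\div Z\geq DP(W)+P^2/N.
\end{equation}

Let $Y=h^{p-2}\mathcal A\hat\nabla P$, so that $Dv(Y)=(p-1)DP(W)$. Applying $h^{p-2}\mathcal A\hat\nabla$ to the identity $vP=\alpha h^p+\beta$ gives $vY=(p-1)(NZ-PW)$. We take the divergence and use \eqref{pb}:
$$v\,\div Y+Dv(Y)\geq(p-1)(N-1)DP(W)=(N-1)Dv(Y).$$
This says that $LP=\div(v^{2-N}Y)\geq0$.

Finally, $L(v^\gamma)=(p-1)\gamma\,\div(v^{\gamma+1-N}W)$. Formula \eqref{Lv} follows from \eqref{P}, because $1-N+\alpha=-a$.
\end{proof}

The maximum principle for $P$ remains valid across the critical points of $v$.

\begin{lemma}\label{MP}
If $\Omega$ is a nonempty bounded open set whose closure lies in the domain of $u$, then $\max_{\overline\Omega}P=\max_{\partial\Omega}P$.
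\end{lemma}

\begin{proof}
Let $\eps>0$ satisfy $\eps a\max_{\overline\Omega}v^{a+1}<\beta$. It suffices to show that $P+\eps v^a$ has no maximum point $x$ in $\Omega$. By Lemma \ref{sub}, $L(P+\eps v^a)>0$ on $\{h>0\}$, so such a point has $h(x)=0$.

Put $v_0=v(x)$ and $P_0=P(x)=\beta/v_0$. Maximality gives
$$\alpha h^p=vP-\beta\leq(P_0-\eps\Theta)(v-v_0),\qquad \Theta=\frac{v(v^a-v_0^a)}{v-v_0}.$$
Here $\Theta$ is extended continuously by the value $av_0^a$ where $v=v_0$. By the choice of $\eps$, we have $0<P_0-\eps\Theta(x)<P_0$. Hence there are $0<T<T'<P_0$ and $\delta>0$ such that $0<P_0-\eps\Theta\leq T$ and $P\geq T'$ on $\overline{B_\delta(x)}\subset\Omega$.

On this ball $v\geq v_0$ and $\alpha h^p\leq T(v-v_0)$. With $d=d(x,\cdot)$, \eqref{lip} gives $v\leq v_0+T^{1/(p-1)}\omega(d)$. Consequently the function
$$v-v_0-(T')^{1/(p-1)}\omega(d)$$
is negative on $\partial B_\delta(x)$ and vanishes at $x$. But \eqref{barrier} gives
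$$\Delta_pv\geq T'\geq\Delta_p\big((T')^{1/(p-1)}\omega(d)\big)\quad\hbox{ in }B_\delta(x).$$
This contradicts the comparison principle.
\end{proof}

\section{Proof of Theorem \ref{main}}

The theorem will follow from a growth estimate around points where $P$ is nearly maximal.

\begin{proposition}\label{growth}
There are $\eta\in(0,1)$ and $c>0$ with the following property. Let $u$ be a positive solution of \eqref{eq} in $B_\Gamma(o)$. Suppose that $P\leq T$ in $B_\Gamma(o)$ and $P(o)\geq(1-\eta)T$. Then
$$\sup_{B_\Gamma(o)}v\geq c\,T^{\frac1{p-1}}\Gamma^{p'}.$$
\end{proposition}

By \eqref{scal} we may take $T=1$. In Lemmas \ref{start}--\ref{reset} we assume only that $P\leq1$ in $\mathcal B=B_\Gamma(o)$. Then $\alpha h^p\leq v-\beta$, so we can define $\rho\geq0$ by
$$v=\beta+\omega(\rho),\qquad\hbox{that is,}\qquad u=U(\rho).$$
By \eqref{lip}, $\rho$ is $1$-Lipschitz along curves in $\mathcal B$. On $\{\rho>0\}$ it is $C^1$, and we put $J=F(\nabla\rho)^p\in[0,1]$. By \eqref{om},
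\begin{equation}\label{J}
h=\omega'(\rho)J^{1/p},\qquad 1-P=\theta\,(1-J),\qquad\hbox{where }\theta=\frac{\omega(\rho)}{\beta+\omega(\rho)}.
\end{equation}
For the model solution, $\rho$ is the distance to the center and $J=1$. Our aim is to show that $\rho$ grows linearly. The first lemma lets us move away from a point where $\rho$ is very small.

\begin{lemma}\label{start}
For every $\tau>0$ there is $\delta=\delta(\tau,N,p)>0$ with the following property. If $\Gamma>1$ and $\rho(o)\leq\delta$, then some $z\in B_1(o)$ satisfies $\rho(z)\geq1/4$ and $1-J(z)\leq\tau$.
\end{lemma}

\begin{proof}
Let $d=d(o,\cdot)$, so that $\rho\leq\delta+d$. Define $\nu\in(0,1)$ by
$$\nu^{p-1}=\min_{0\leq t\leq1}\big(U(\delta+t)/U(t)\big)^{p^*-1}.$$
Then $\nu\to1$ as $\delta\to0$. By \eqref{barrier},
$$-\Delta_p(\nu U(d))\leq U(\delta+d)^{p^*-1}\leq u^{p^*-1}=-\Delta_pu\quad\hbox{ in }B_1(o).$$
The comparison principle provides a point $y$ with $d(y)=1$ and
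$$\nu U(1)-u(y)\geq\nu U(0)-u(o)\geq(\nu-1)U(0).$$
Since $U$ is strictly decreasing, $\rho(y)\geq1-\delta'$, where $\delta'=\delta'(\delta,N,p)>0$ tends to $0$ with $\delta$.

Let $\gamma:[0,1]\to\mathcal B$ be a minimal geodesic from $o$ to $y$. Then $\rho(\gamma(1/2))\leq1/2+\delta$, and $\rho\circ\gamma\geq1/2-\delta'$ on $[1/2,1]$. For $\delta'\leq1/4$, the mean value theorem gives $t\in(1/2,1)$ such that $F(\nabla\rho)\geq1-2\delta-2\delta'$ at $z=\gamma(t)$. Take $\delta$ small.
\end{proof}

The next lemma is where Moser's iteration is applied to the Bochner inequality.

\begin{lemma}\label{step}
There are $\tau_0,c_0\in(0,1/16]$ and $C_1\geq1$ with the following property. Suppose that $r=\rho(z)>0$, $B_{r/2}(z)\subset\mathcal B$ and $\tau=1-J(z)\leq\tau_0$. Then some $z'\in B_{r/4}(z)$ satisfies
$$\rho(z')\geq(1+c_0)r,\qquad 1-J(z')\leq C_1\tau.$$
\end{lemma}

\begin{proof}
In $B_{r/2}(z)$ we have $r/2\leq\rho\leq3r/2$. With $K=2^{p'}$, the quotients $v/v(z)$ and $\theta/\theta(z)$ therefore lie in $[K^{-1},K]$. By \eqref{J}, the continuous function $\psi=(1-P)/\theta(z)$ satisfies
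$$K^{-1}(1-J)\leq\psi\leq K(1-J)\quad\hbox{ in }B_{r/2}(z),\qquad \psi(z)=\tau.$$
On the open set $O=\{x\in B_{r/2}(z):\psi(x)<1/(2K)\}$ we have $J>1/2$, so $h$ is comparable to $\omega'(r)$ there. In particular $\psi$ is smooth in $O$, and $L\psi\leq0$ in $O$ by Lemma \ref{sub}.

Let $\varphi=\min\{\psi,1/(4K)\}$. Define
$$Y=\Big(\frac v{v(z)}\Big)^{2-N}\Big(\frac h{\omega'(r)}\Big)^{p-2}\mathcal A\hat\nabla\varphi\quad\hbox{ in }O,$$
and $Y=0$ in the rest of $B_{r/2}(z)$. In $O$, the function $\varphi$ is the minimum of two supersolutions of $L$. In the open set $\{\psi>1/(4K)\}$ it is constant. These two sets cover $B_{r/2}(z)$, so $\varphi$ is locally Lipschitz and $\div Y\leq0$ in this ball. By \eqref{unif} and \eqref{dual}, the remaining conditions in \eqref{struct} hold with $s=2$ and a constant depending only on $N,p,\lambda,\Lambda$.

Since $\varphi\geq(1-J)/(4K^3)$, Lemma \ref{WH} with $q=1$ gives
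\begin{equation}\label{avg}
\fint_{B_{r/4}(z)}(1-J)\,dm\leq C\varphi(z)\leq C\tau.
\end{equation}

By \eqref{J} we have $P\geq J$. If $\tau_0$ is small, \eqref{avg} and Theorem \ref{comp}(i) show that the mean of $P$ on $B_{r/32}(z)$ is at least $1/2$. Let $y$ be a maximum point of $v$ on $\overline{B_{r/8}(z)}$. We apply Lemma \ref{mass} in $B_{r/8}(z)$ to the function $v(y)-v$, for which $f=P$. This gives
$$\tfrac12m(B_{r/32}(z))\leq Cr^{-p}m(B_{r/16}(z))\big(v(y)-v(z)\big)^{p-1}.$$
Hence $\omega(\rho(y))\geq\omega(r)+cr^{p'}$, and so $\rho(y)\geq(1+2c_0)r$ for some $c_0\in(0,1/16]$.

The ball $B_{c_0r}(y)$ lies in $B_{r/4}(z)$, and $\rho\geq(1+c_0)r$ on it. Its measure is at least $(2c_0)^Nm(B_{r/4}(z))$. By \eqref{avg}, it contains a point $z'$ with $1-J(z')\leq C_1\tau$.
\end{proof}

We fix $C_0=1/c_0$ and $A=C_0+1$.

\begin{lemma}\label{climb}
For every $E\geq1$ there is $\tau(E)>0$, depending also on $N,p,\lambda,\Lambda$, with the following property. Suppose that $\ell>0$, $B_{C_0\ell}(z)\subset\mathcal B$, $\rho(z)\geq\ell/E$ and $1-J(z)\leq\tau(E)$. Then $\rho\geq\ell$ at some point of $B_{C_0\ell}(z)$.
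\end{lemma}

\begin{proof}
Choose an integer $j\geq0$ with $(1+c_0)^j\geq E$, and put $\tau(E)=\tau_0C_1^{-j}$. Starting from $z_0=z$, we apply Lemma \ref{step} at $z_i$ to obtain $z_{i+1}$, as long as $\rho(z_i)<\ell$. The values $\rho(z_i)$ increase at least by the factor $1+c_0$, so at most $j$ steps occur. At each of them $1-J(z_i)\leq C_1^i\tau(E)\leq\tau_0$. Also, if $\rho(z_i)<\ell$, then
$$d(z,z_i)+\frac{\rho(z_i)}2\leq\frac\ell4\sum_{l\geq1}(1+c_0)^{-l}+\frac\ell2<C_0\ell.$$
Thus $B_{\rho(z_i)/2}(z_i)\subset B_{C_0\ell}(z)$ and every step is legitimate. The last point is the required one.
\end{proof}

The error allowed in Lemma \ref{climb} deteriorates as $E$ grows. The following lemma lets us use it with one fixed $E$ at all large scales.

\begin{lemma}\label{reset}
There is $\eps\in(0,1/2)$ with the following property. Suppose that $r\geq1/\eps$, $2Ar\leq\Gamma$, and $\rho\geq r$ at some point of $B_{Ar}(o)$. Then there is a point $z$ with
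$$d(o,z)\leq r,\qquad \rho(z)\geq\eps r,\qquad P(z)\geq P(o).$$
\end{lemma}

\begin{proof}
If $\rho(o)\geq\eps r$, take $z=o$. Otherwise, let $\Omega$ be the connected component of $\{x\in\mathcal B:\rho(x)<\eps r\}$ that contains $o$. We claim that $\Omega\subset B_r(o)$ if $\eps$ is small. Granting this, $\rho=\eps r$ on $\partial\Omega$, and Lemma \ref{MP} provides $z\in\partial\Omega$.

Suppose that the claim fails. Since $\Omega$ is connected, it contains points $x_j$ with $d(o,x_j)=2j\eps r$ for all integers $0\leq j\leq1/(2\eps)$. The balls $B_{\eps r}(x_j)$ are pairwise disjoint and lie in $B_{Ar}(o)$. There are at least $1/(2\eps)$ of them. By Theorem \ref{comp}(i),
$$m(B_{\eps r}(x_j))\geq\Big(\frac\eps{2A}\Big)^Nm(B_{Ar}(o)).$$
On each of them $\rho\leq2\eps r$. As $\eps r\geq1$, it follows that $u\geq U(2\eps r)\geq c(\eps r)^{-k}$ there. On the other hand, the hypothesis gives $\inf_{B_{Ar}(o)}u\leq U(r)\leq Cr^{-k}$.

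Now apply Lemma \ref{WH} to $u$ with $q=(N-\frac12)/k$, which is less than $N/k$. We obtain
$$c\,\eps^{N-1}(\eps r)^{-kq}\leq\fint_{B_{Ar}(o)}u^qdm\leq Cr^{-kq}.$$
This means that $\eps^{-1/2}\leq C$, which is false for small $\eps$.
\end{proof}

\noindent\textit{Proof of Proposition \ref{growth}.}
Fix $\eps$ as in Lemma \ref{reset} and put $r_*=1/\eps$. Let $\delta\in(0,1)$ be given by Lemma \ref{start} for $\tau=\tau(4r_*)$. Choose $\eta\in(0,1)$ so small that
$$\eta\,\frac{\beta+\omega(\delta)}{\omega(\delta)}\leq\min\{\tau(r_*/\delta),\ \tau(2/\eps)\}.$$
Since $P(o)\geq1-\eta$, formula \eqref{J} shows that
\begin{equation}\label{good}
\rho(z)\geq\delta,\quad P(z)\geq P(o)\quad\Longrightarrow\quad1-J(z)\leq\min\{\tau(r_*/\delta),\ \tau(2/\eps)\}.
\end{equation}

If $\Gamma<2Ar_*$, the proposition follows from $v\geq\beta$. So let $\Gamma\geq2Ar_*$. We prove by induction, for all $r=2^jr_*$ with $j\geq0$ and $2Ar\leq\Gamma$, that
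\begin{equation}\label{ind}
\rho\geq r\ \hbox{ at some point of }B_{Ar}(o).
\end{equation}

Let $r=r_*$. If $\rho(o)\leq\delta$, apply Lemma \ref{climb} with $\ell=r_*$ and $E=4r_*$ at the point $z$ given by Lemma \ref{start}. If $\rho(o)>\delta$, apply it with $\ell=r_*$ and $E=r_*/\delta$ at $z=o$, using \eqref{good}. In both cases $B_{C_0r_*}(z)\subset B_{Ar_*}(o)$, and \eqref{ind} follows.

Suppose that \eqref{ind} holds for $r$ and that $4Ar\leq\Gamma$. Let $z$ be given by Lemma \ref{reset}. Then $\rho(z)\geq\eps r\geq1$, so $1-J(z)\leq\tau(2/\eps)$ by \eqref{good}. Moreover $B_{2C_0r}(z)\subset B_{2Ar}(o)$. Lemma \ref{climb} with $\ell=2r$ and $E=2/\eps$ gives \eqref{ind} for $2r$.

The largest admissible $r$ exceeds $\Gamma/(4A)$. Hence $\sup_{\mathcal B}v\geq\omega(\Gamma/(4A))=c\,\Gamma^{p'}$.
\qed

\vspace{2mm}
\noindent\textit{Proof of Theorem \ref{main}.}
Fix $x\in B_R(o)$. We use the point selection familiar from Schoen's argument. Let $y$ maximize $(R/2-d(x,\cdot))^pP$ on $\overline{B_{R/2}(x)}$, and put $t=R/2-d(x,y)>0$. Define $\vartheta\in(0,1)$ by $(1-\vartheta)^p=1-\eta$. On the ball $B_{\vartheta t}(y)\subset B_{R/2}(x)$ we have $P\leq T:=P(y)/(1-\eta)$. Proposition \ref{growth}, applied to this ball, gives
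\begin{equation}\label{loc}
(R/2)^pP(x)\leq t^pT\leq C\Big(\sup_{B_{R/2}(x)}v\Big)^{p-1}.
\end{equation}

The set $B_{R/2}(x)\cap B_R(o)$ contains a ball $B'$ of radius $R/4$, centered on a minimal geodesic from $x$ to $o$. Since $B_R(x)\subset B_{2R}(o)$, Theorem \ref{comp}(i) and Lemma \ref{WH} with $q=p-1$ yield
$$\inf_{B_R(o)}u\leq\Big(\fint_{B'}u^qdm\Big)^{1/q}\leq C\Big(\fint_{B_{R/2}(x)}u^qdm\Big)^{1/q}\leq C\inf_{B_{R/2}(x)}u.$$
Together with \eqref{loc}, this proves that
\begin{equation}\label{est}
P\leq CR^{-p}\Big(\inf_{B_R(o)}u\Big)^{-p/k}\quad\hbox{ in }B_R(o).
\end{equation}
Finally, $p/k=p(p-1)/(N-p)$, and \eqref{P} can be written as
$$P=u^{-p/k}\big(\alpha a^{-p}F(\nabla\log u)^p+\beta u^{p^*-p}\big).$$
So \eqref{est} is the asserted estimate.
\qed

\section{Proof of Theorem \ref{class}}

Let $u$ be a positive solution of \eqref{eq} on $M$, and fix $o\in M$. Constants denoted by $C_u$ may depend on $u$, $o$ and the space.

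\vspace{2mm}
\noindent\textit{Step 1. $P$ is bounded.}
Let $d=d(o,\cdot)$. Since $(k+1)(p-1)=N-1$, inequality \eqref{radial} gives $\Delta_p(d^{-k})\geq0$ in $M\setminus\{o\}$. Let $u_0$ be the minimum of $u$ on $\overline{B_1(o)}$. We compare $u$ with $u_0(d^{-k}-R^{-k})$ on $\{1<d<R\}$ and let $R\to\infty$. This gives
$$\inf_{B_R(o)}u\geq u_0R^{-k}\quad\hbox{ for }R\geq1.$$
By \eqref{est}, $P\leq Cu_0^{-p/k}$ on $M$. After the scaling \eqref{scal}, we may assume that $\sup_MP=1$. The functions $\rho$ and $J$ of Section 4 are then defined on $M$ and on $\{\rho>0\}$ respectively, and $\rho$ is $1$-Lipschitz.

\vspace{2mm}
\noindent\textit{Step 2. $v$ tends to infinity at infinity.}
Estimate \eqref{est} at the point $o$ gives $\inf_{B_R(o)}u\leq C_uR^{-k}$ for all $R$. By Lemma \ref{mass},
$$\int_{B_{R/2}(o)}u^{p^*-1}dm\leq C_uR^{-N}m(B_R(o)).$$
The left side is positive and nondecreasing in $R$, and the right side is nonincreasing. Therefore
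$$\int_Mu^{p^*-1}dm<\infty,\qquad \Theta_\infty:=\lim_{R\to\infty}R^{-N}m(B_R(o))>0.$$
The limit $\Theta_\infty$ does not depend on the center, so $m(B_1(x))\geq\Theta_\infty$ for all $x$ by Theorem \ref{comp}(i). Hence
$$\Theta_\infty\,U(\rho(x)+1)^{p^*-1}\leq\int_{B_1(x)}u^{p^*-1}dm\longrightarrow0\quad\hbox{ as }x\to\infty.$$
Thus $\rho$ and $v$ tend to infinity.

\vspace{2mm}
\noindent\textit{Step 3. There is a point where $\rho>0$ and $P=1$.}
By Step 2, for each $\eps>0$ the function $P-\eps v^{a/2}$ has a maximum point $x_\eps$, and $P(x_\eps)\to1$ as $\eps\to0$. If $h(x_\eps)>0$, then at this point
$$0\geq L(P-\eps v^{a/2})\geq-\eps L(v^{a/2}).$$
So \eqref{Lv} shows that $h(x_\eps)^p\leq2\beta/a$, which also holds if $h(x_\eps)=0$. It follows that $v(x_\eps)=(\alpha h(x_\eps)^p+\beta)/P(x_\eps)$ stays bounded. By Step 2, a subsequence of $x_\eps$ converges to a point $x$ with $P(x)=1$.

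If $\rho(x)>0$, we are done. If $\rho(x)=0$, we apply Lemma \ref{start} with center $x$ and let $\tau\to0$. By compactness we find a point with $\rho\geq1/4$ and $J=1$, and there $P=1$ by \eqref{J}.

\vspace{2mm}
\noindent\textit{Step 4. $\rho$ is a distance function.}
The set $G=\{\rho>0,\ P=1\}$ is relatively closed in $\{\rho>0\}$. At its points $h>0$ by \eqref{J}, so $G$ is open by Lemma \ref{sub} and Hopf's strong maximum principle. Hence $G$ contains a connected component $\Omega$ of $\{\rho>0\}$, and $\rho=0$ on $\partial\Omega$.

In $\Omega$ the function $\rho$ is smooth and $F(\nabla\rho)=1$. By \eqref{om}, the equation $\Delta_pv=1$ becomes $\div(\rho\nabla\rho)=N$, that is,
$$\Delta\rho=\frac{N-1}{\rho}\quad\hbox{ in }\Omega.$$
Fix $y\in\Omega$. The integral curve of $-\nabla\rho$ starting at $y$ has unit speed, and $\rho$ decreases along it at unit rate. By completeness it converges, at time $\rho(y)$, to a point $x_0$ with $\rho(x_0)=0$.

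From now on let $d=d(x_0,\cdot)$. Then $\rho\leq d$ on $M$ by the Lipschitz bound, while $d(y)\leq\rho(y)$. So $\varphi=d-\rho$ is nonnegative and vanishes at $y$. By Theorem \ref{comp}(ii),
$$\div(\nabla d-\nabla\rho)\leq\frac{N-1}d-\frac{N-1}\rho\leq0\quad\hbox{ in }\Omega.$$
In view of \eqref{mono}, Lemma \ref{WH} applies to $\varphi$ with $s=2$ and $Y=\nabla d-\nabla\rho$. It shows that the zero set of $\varphi$ in $\Omega$ is open. Thus $\rho=d$ on $\overline\Omega$, and therefore $\partial\Omega=\{x_0\}$. Since $M\setminus\{x_0\}$ is connected, it coincides with $\Omega$. We conclude that
\begin{equation}\label{concl}
v=\beta+\omega(d),\qquad \div(d\,\nabla d)=N\quad\hbox{ on }M.
\end{equation}

\vspace{2mm}
\noindent\textit{Step 5. Conclusion.}
For an arbitrary point $x_0$, put $d=d(x_0,\cdot)$ and $\mathcal V(r)=m(B_r(x_0))$. By \eqref{radial}, $\mu=N-\div(d\,\nabla d)$ is a nonnegative Radon measure, and
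$$\int(r-d)_+\,d\mu=N\int(r-d)_+dm-\int_{B_r(x_0)}d(x_0,\cdot)\,dm=(N+1)\int_0^r\mathcal V(t)\,dt-r\mathcal V(r).$$
Hence $\mu=0$ if and only if $r^{-N}\mathcal V(r)$ is constant. In that case $N=n$, because $\mathcal V(r)$ is comparable to $r^n$ for small $r$.

By \eqref{concl}, this applies to the point $x_0$ found in Step 4. Undoing the scaling, we get
\begin{equation}\label{vT}
v=\frac\beta T+T^{\frac1{p-1}}\omega(d)
\end{equation}
for some $T>0$, which is \eqref{bubble}.

Conversely, suppose that $N=n$ and that $r^{-n}\mathcal V(r)$ is constant. Then $\mu=0$. By \eqref{om}, each function \eqref{vT} satisfies $\Delta_pv=T=(\alpha h^p+\beta)/v$ weakly. So each function \eqref{bubble} solves \eqref{eq}.
\qed

\vspace{2mm}
It remains to deduce the corollaries.

\noindent\textit{Proof of Corollary \ref{riem}.}
If $M$ were compact, testing the equation with the constant $1$ would give a contradiction. So Theorem \ref{class} applies, with $N=n$ and $m={\rm vol}_g$. The constant value of $r^{-n}m(B_r(x_0))$ is its limit as $r\to0$, namely the volume of the Euclidean unit ball. By the equality case of Bishop's volume comparison, $M$ is isometric to $\R^n$.
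\qed

\vspace{2mm}
\noindent\textit{Proof of Corollary \ref{harn}.}
All balls are centered at $o$. Since $P\geq\beta u^{1/a}$, the first inequality is the $a$-th power of \eqref{est}. Combining it with Lemma \ref{mass}, we have
$$\int_{B_{R/2}}u^{p^*}dm\leq CR^{-p}m(B_R)\sup_{B_R}u\cdot\Big(\inf_{B_R}u\Big)^{p-1}\leq CR^{-N}m(B_R).$$
Now test \eqref{eq} with $\zeta^pu$, where $\zeta$ is a cut-off function in $B_{R/2}$ with $\zeta=1$ on $B_{R/4}$ and $F^*(D\zeta)\leq C/R$. By the inequalities of Young and H\"older,
$$\int_{B_{R/4}}F(\nabla u)^pdm\leq C\int_{B_{R/2}}u^{p^*}dm+CR^{-p}m(B_R)^{\frac pN}\Big(\int_{B_{R/2}}u^{p^*}dm\Big)^{1-\frac pN}.$$
The right side is at most $CR^{-N}m(B_R)$.
\qed

\end{document}
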